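# Complemented subspaces of separable dual Banach spaces

Claude

*Autonomous unpublished manuscript*

**Abstract.** *We construct a Banach space $X$ that is complemented in $X^{**}$, where $X^{**}$ is separable, but that is not isomorphic to any dual space. Thus a complemented subspace of a separable dual need not be a dual. In fact, no dual space containing $X$ embeds into $X$, and $X$ is not Lipschitz equivalent to a dual space. The same example shows that a space complemented in its bidual need not admit an equivalent norm for which it is $1$-complemented in its bidual, even when the constant $1+\varepsilon$ can be achieved for every $\varepsilon>0$. The space $X$ is the predual of an iterated James sum.*

## 1. Introduction.

A Banach space $Z$ is *complemented in its bidual* if there is a bounded linear operator $P$ satisfying
$$
P:Z^{**}\to Z,\qquad Pz=z\quad\text{for all } z\in Z. \tag{1.1}
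$$
Every dual space has such a projection of norm one. Up to isomorphism, the spaces satisfying (1.1) are the complemented subspaces of dual spaces, and $Z$ is isomorphic to a dual space exactly when $P$ can be chosen with a $w^*$-closed kernel.

The standard example separating these notions is $L^1(0,1)$. However, $L^1(0,1)$ fails the Radon–Nikodým property, so it does not even embed into a separable dual. It is also $1$-complemented in its bidual. This leaves two old questions. Is every complemented subspace of a *separable* dual isomorphic to a dual space? Can every space satisfying (1.1) be renormed so that (1.1) holds with $\|P\|=1$? We have not traced who first asked them, and we know of no earlier answer to either.

There are several partial results. Talagrand [T] proved that separable Banach lattices with the Radon–Nikodým property are dual spaces. By work of Godefroy and Kalton (see [G], [GK]), a space that does not contain $\ell^1$ and is $1$-complemented in its bidual is a dual space. In the other direction, Lindenstrauss [L1] found a subspace of $\ell^1$ that is not complemented in any dual. The closest earlier example is due to Cabello Sánchez and Castillo [CC]. It is a space that is not isomorphic to a dual, although it contains a copy of $\ell^2$ for which the quotient is a separable dual. Our space is an extension of the same kind. The new point is that it is complemented in a separable dual.

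We answer both questions in the negative with a single space $X$. The obstruction resembles the one in the proof by Odell and Tylli that James' tree space fails the weakly compact approximation property [OT, Thm. 6.5]. They move along a branch until a given weakly compact operator has nearly stabilized, turn into a new branch, and repeat. The square variation norm makes the sum of $n$ such pieces of order $\sqrt n$, which is too small for the sum of their images. We run a similar argument inside $X^{**}$, with $w^*$-continuity in place of weak compactness. The space is arranged so that the limits along the branches lie in $X$, while the pieces themselves lie in a complement of $X$.

In section 2 we recall the James sums of [J], [L2] and [B]. In section 3 we define $X$ and prove that it is complemented in $X^{**}$, and that all of its iterated duals are separable (Theorem 3.2).

In section 4 we show that every operator $\ell^2\to X$ is compact, whereas every dual space containing $X$ admits a non-compact operator from $\ell^2$ (Theorem 4.2). This answers the first question.

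Section 5 answers the second question (Theorem 5.3). We also show there that the example is sharp in two respects. The projection can be given norm at most $1+\varepsilon$ by renorming, and there is no example for which $X^{**}/X$ is quasi-reflexive.

All spaces are real, and unexplained notation is as in [LT].

## 2. James sums and their duals.

Let $Y$ be a Banach space, let $(G_n)$ be a sequence of finite-dimensional subspaces of $Y$, and let $1<p<\infty$. For $g=(g_n)\in\prod_n G_n$ and a finite interval $I\subset\mathbf N$, put $g(I)=\sum_{n\in I}g_n$. The *James sum* $J=J_p(G_n)$ consists of those $g$ for which
$$
\|g\|=\sup_{k;\ I_1<\dots<I_k}\Big(\sum_{j=1}^k\|g(I_j)\|^p\Big)^{1/p}<\infty. \tag{2.1}
$$
For $Y=G_n=\mathbf R$ and $p=2$ this is James' space in its boundedly complete basis. If $y\in G_n$, then $\iota_ny$ denotes the sequence with $y$ in position $n$ and zeros elsewhere, so that $\|\iota_ny\|=\|y\|$. A *block sequence* is a sequence of finitely supported elements with successive supports.

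By (2.1), restriction to an interval is a contraction on $J$, and $\|\sum w_i\|^p\ge\sum\|w_i\|^p$ for finite block sequences. Hence the coordinates form a bimonotone boundedly complete decomposition of $J$. Let $J_*\subset J^*$ be the norm closure of the functionals that depend on finitely many coordinates. We use the following standard consequences (cf. [LT, 1.b and 1.g]).

- The space $J$ is canonically isometric to $(J_*)^*$, and $w^*$-convergence of bounded sequences in $J$ is coordinatewise convergence.
- A functional $\phi\in J^*$ belongs to $J_*$ if and only if $\phi(w_i)\to0$ for every bounded block sequence $(w_i)$.
- The *summation map* $\sigma g=\sum_ng_n$ is a contraction $J\to Y$.

A sequence $(x_i)$ has an *upper $\ell^r$-estimate* with constant $K$ if $\|\sum a_ix_i\|\le K(\sum|a_i|^r)^{1/r}$ for all finitely supported $(a_i)$. If $r>1$, such a sequence is weakly null.

**Lemma 2.1.** *Let $(w_i)$ be a block sequence in $J_p(G_n)$ with $\sigma w_i=0$ and $\|w_i\|\le M$ for all $i$. Then $(w_i)$ has an upper $\ell^p$-estimate with constant $2M$.*

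*Proof.* Put $g=\sum a_iw_i$, and let $I$ be an interval. If $I$ contains or misses the support of $w_i$, then $w_i(I)=0$. This leaves at most two values of $i$, so that
$$
\|g(I)\|^p\le2^{p-1}\sum_i|a_i|^p\|w_i(I)\|^p .
$$
Now sum over $I_1<\dots<I_k$. $\square$

The next lemma is essentially due to James [J] and Lindenstrauss [L2]. We include the proof in the form needed here.

**Lemma 2.2.** *Suppose that $G_1\subset G_2\subset\dots$ and that $\bigcup_nG_n$ is dense in $Y$. Put $J=J_p(G_n)$. Then*
$$
(\Lambda\phi)(y)=\lim_{n\to\infty}\phi(\iota_ny),\qquad \phi\in J^*,\ y\in\textstyle\bigcup_nG_n,
$$
*defines a contraction $\Lambda:J^*\to Y^*$ such that $\Lambda\sigma^*=I$ and $\ker\Lambda=J_*$. In particular, $\sigma$ is onto and $J^*=J_*\oplus\sigma^*Y^*$.*

*Proof.* If $y\in G_{n_1}$ and $n_1<n_2<\dots$, then $(\iota_{n_{2i}}y-\iota_{n_{2i-1}}y)_i$ is weakly null by Lemma 2.1. Hence the limit exists. It is linear in $y$ and bounded by $\|\phi\|\,\|y\|$, so it extends to an element of $Y^*$. Clearly $\Lambda\sigma^*=I$ and $\Lambda=0$ on $J_*$.

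Suppose that $\Lambda\phi=0$ but $\phi\notin J_*$. Then there are $\delta>0$ and a normalized block sequence $(w_i)$ with $\phi(w_i)>2\delta$. Since $\sigma w_i\in\bigcup_nG_n$, we may pick $n_i$ beyond the support of $w_i$ so that $|\phi(\iota_{n_i}\sigma w_i)|<\delta$. The elements $w_i-\iota_{n_i}\sigma w_i$ have sum zero and norm at most $2$, and $\phi$ exceeds $\delta$ on each of them. A subsequence of them is a block sequence, which contradicts Lemma 2.1.

Finally, $\sigma^*$ has a bounded left inverse, so $\sigma$ is onto. $\square$

## 3. The space $X$ is complemented in $X^{**}$.

We apply the construction of section 2 twice, with different exponents. Let $(e_k)$ be the unit vector basis of $\ell^3$, and let $(e_k^*)\subset\ell^{3/2}$ be its biorthogonal sequence. Put $D_n=[e_1,\dots,e_n]$ and
$$
U=J_2(D_n),\qquad B=U_* .
$$
Let $L:U\to\ell^3$ be the summation map, and put $V=\ker L$. By Lemma 2.2,
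$$
U^*=B\oplus L^*\ell^{3/2}=B\oplus V^\perp . \tag{3.1}
$$
Thus restriction to $V$ is an isomorphism of $B$ onto $V^*$. We denote its inverse by $R:V^*\to B$.

Let $U_n$ be the finite-dimensional space of those $u\in U$ that are supported in $[1,n]$, and put
$$
G_n=\{u\in U_n: Lu\in\mathbf Re_n\},\qquad V_n=U_n\cap V\subset G_n .
$$
The spaces $V_n$ increase, and their union is dense in $V$. Indeed, if $u\in V$ and $u^{(n)}$ is its restriction to $[1,n]$, then $u^{(n)}-\iota_nLu^{(n)}$ belongs to $V_n$ and converges to $u$. Define
$$
E=J_4(G_n),\qquad F=J_4(V_n)\subset E,\qquad X=E_* . \tag{3.2}
$$
Thus $X^*=E$ and $X^{**}=E^*$. Let $q:E\to U$ be the summation map. Since $Lqg=\sum_nLg_n$ and $Lg_n\in\mathbf Re_n$, we have
$$
F=\ker(Lq). \tag{3.3}
$$
Lemma 2.2 applies to $F$, whose summation map is $q|_F:F\to V$. It does not apply to $E$, because the spaces $G_n$ do not increase.

The main technical step is to lift the partial sums of a vector in $\ell^3$ to a sequence of finite $4$-variation in $U$. We write the lifting as a sum of sequences that are constant on blocks. As in [OT, Thm. 2.2], only the increments between different blocks have to be counted. The dyadic splitting is the classical chaining device; compare the lifting of Hölder paths in [LV].

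**Lemma 3.1.** *The operator $Lq:E\to\ell^3$ is onto.*

*Proof.* Let $d=\sum d_ie_i\in\ell^3$ with $\|d\|<1$. Put $t_0=0$ and $t_n=\sum_{i\le n}|d_i|^3$. For $0\le t<1$ define
$$
\gamma(t)=\sum_i\operatorname{sgn}(d_i)\,m\big([0,t]\cap[t_{i-1},t_i]\big)^{1/3}e_i ,
$$
where $m$ denotes length. Then $\gamma(t_n)=\sum_{i\le n}d_ie_i$, and $\gamma(t)\in D_n$ for $t\le t_n$. The inequality $(a+b)^{1/3}-a^{1/3}\le b^{1/3}$ for $a,b\ge0$ gives
$$
\|\gamma(t')-\gamma(t)\|\le|t'-t|^{1/3}. \tag{3.4}
$$

Put $\tau_j(t)=2^{-j}\lfloor2^jt\rfloor$, and for $j\ge1$ and $n\ge0$ let
$$
d_{j,n}=\gamma(\tau_j(t_n))-\gamma(\tau_{j-1}(t_n)) .
$$
Here $d_{j,0}=0$ and $d_{j,n}\in D_n$ for $n\ge1$. By (3.4) we have $\|d_{j,n}\|\le2^{-j/3}$ and $\sum_jd_{j,n}=\gamma(t_n)$. Moreover, for fixed $j$ the vector $d_{j,n}$ depends only on $\tau_j(t_n)$. This number is non-decreasing in $n$ and takes at most $2^j$ values.

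For finitely supported $x\in\ell^3$ put $\lambda(x)=\iota_kx\in U$, where $k\ge1$ is the least integer with $x\in D_k$. The non-linear map $\lambda$ satisfies $L\lambda(x)=x$, $\|\lambda(x)\|=\|x\|$ and $\lambda(D_n)\subset U_n$. Define
$$
y_n=\sum_{j=1}^\infty\lambda(d_{j,n})\quad(n\ge0),\qquad g_n=y_n-y_{n-1}\quad(n\ge1).
$$
The series converge absolutely. We have $y_0=0$, $y_n\in U_n$ and $Ly_n=\gamma(t_n)$. Hence $Lg_n=d_ne_n$, so that $g_n\in G_n$.

It remains to estimate the norm of $g=(g_n)$. Let $I_1<\dots<I_k$ be intervals, where $I_l=[a_l,b_l]$. Then
$$
g(I_l)=\sum_{j=1}^\infty\big(\lambda(d_{j,b_l})-\lambda(d_{j,a_l-1})\big).
$$
For fixed $j$, the $j$th term is non-zero for at most $2^j$ values of $l$, and its norm is at most $2\cdot2^{-j/3}$. Minkowski's inequality gives
$$
\Big(\sum_l\|g(I_l)\|^4\Big)^{1/4}\le2\sum_{j=1}^\infty2^{j/4-j/3}<\infty .
$$
Thus $g\in E$ and $Lqg=d$. $\square$

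**Theorem 3.2.** *We have $X^{**}=X\oplus q^*B$, where $q^*B\approx B$. All iterated duals of $X$ are separable. In particular, $X$ is a complemented subspace of a separable dual space.*

*Proof.* We first describe how $X$ acts on $F$, and then write down the projection.

*Step 1.* Let $C=F^\perp\subset E^*$.

**Claim 1.** *$C\approx\ell^{3/2}$ and $C\subset X$.*

*Proof of Claim 1.* By (3.3) and Lemma 3.1, the operator $(Lq)^*$ is an isomorphism of $\ell^{3/2}$ onto $C$. Hence $C$ is the closed linear span of the functionals $c_k=(Lq)^*e_k^*$. We have
$$
c_k(g)=e_k^*(Lg_k),\qquad g\in E . \tag{3.5}
$$
So $c_k$ depends on a single coordinate, and $c_k\in X$.

**Claim 2.** *A functional $z\in E^*$ belongs to $X$ if and only if $z|_F\in F_*$.*

*Proof of Claim 2.* Restriction to $F$ maps $X$ into $F_*$. The adjoint of this map is the isometric inclusion $F\to E$, so the map is onto. If $z|_F\in F_*$, it follows that $z-x\in F^\perp=C$ for some $x\in X$. Then $z\in X$ by Claim 1.

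*Step 2.* Let $\Lambda:F^*\to V^*$ be the operator given by Lemma 2.2 for $F$. Define
$$
Qz=q^*R\Lambda(z|_F),\qquad z\in E^*=X^{**}. \tag{3.6}
$$
For $\psi\in V^*$ we have $(q^*R\psi)|_F=(q|_F)^*\psi$, and therefore
$$
\Lambda\big((q^*R\psi)|_F\big)=\psi .
$$
This identity shows that $q^*R$ is an isomorphism of $V^*$ onto $q^*B$, and that $Q$ is a bounded projection onto $q^*B$. It also shows that $Qz=0$ if and only if $\Lambda(z|_F)=0$. By Lemma 2.2 and Claim 2, this happens if and only if $z\in X$. Hence $X^{**}=X\oplus q^*B$.

Finally, $X^*=E$, $E^*\approx X\oplus B$, $B^*=U$ and $U^*\approx B\oplus\ell^{3/2}$. By induction, every iterated dual of $X$ is isomorphic to a finite sum of the separable spaces $X$, $E$, $B$, $U$, $\ell^3$ and $\ell^{3/2}$. $\square$

*Remark 3.3.* Let $W=\ker q$, which is contained in $F$. Lemma 2.2 gives $F^*=F_*\oplus W^\perp$, so that $X/C\approx F_*\approx W^*$. Thus there is an exact sequence
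$$
0\to\ell^{3/2}\to X\to W^*\to0 ,
$$
which has the same shape as the sequence in [CC].

## 4. $X$ is not isomorphic to a dual space.

We turn to the first question from the Introduction.

**Question 4.1.** *Is every complemented subspace of a separable dual space isomorphic to a dual space?*

The complement $q^*B$ is not $w^*$-closed, but this alone does not exclude other complements. We therefore use an isomorphic invariant. Recall that there is a non-compact operator $\ell^2\to Z$ if and only if $Z$ contains a sequence $(z_i)$ with an upper $\ell^2$-estimate and $\inf_i\|z_i\|>0$.

It helps to picture $U$ as a space of functions on a tree with one branch for each $k$. The $k$th branch carries the scalars $e_k^*(u_n)$ for $n\ge k$, so it starts only at level $k$.

**Theorem 4.2.** *Let $X$ be the space defined in (3.2).*

(i) *Every bounded operator $\ell^2\to X$ is compact.*

(ii) *If a dual space $Z$ contains an isomorphic copy of $X$, then there is a non-compact operator $\ell^2\to Z$.*

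(iii) *No dual space containing a copy of $X$ embeds into $X$. In particular, $X$ is not isomorphic to a dual space.*

*Proof.* (i) Suppose that $(x_i)\subset X$ has an upper $\ell^2$-estimate with constant $K$, and that $\inf_i\|x_i\|>0$.

**Claim 1.** *$\|x_i|_F\|\to0$ as $i\to\infty$.*

*Proof of Claim 1.* Otherwise we may assume that $\|x_i|_F\|>3\delta>0$ for all $i$. We choose indices $i_1<i_2<\dots$ and a block sequence $(w_k)\subset F$ such that
$$
qw_k=0,\qquad\|w_k\|\le2,\qquad x_{i_k}(w_k)>\delta . \tag{4.1}
$$
Suppose that the blocks chosen so far are supported in $[1,m]$. The elements of $E$ supported in $[1,m]$ form a finite-dimensional space. Since $(x_i)$ is weakly null, there is $i_k>i_{k-1}$ such that $x_{i_k}$ has norm less than $\delta$ on this space.

Pick a finitely supported $g\in F$ with $\|g\|\le1$ and $x_{i_k}(g)>3\delta$. Its restriction $g'$ to $(m,\infty)$ satisfies $\|g'\|\le1$ and $x_{i_k}(g')>2\delta$. The vector $v=qg'$ has norm at most $1$ and lies in $V_n$ for all large $n$. Moreover $x_{i_k}(\iota_nv)\to0$ as $n\to\infty$, because $x_{i_k}\in E_*$. Hence $w_k=g'-\iota_nv$ satisfies (4.1) for large $n$.

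Now average over signs $\theta_k=\pm1$. By (4.1) and Lemma 2.1,
$$
\delta N<\sum_{k=1}^Nx_{i_k}(w_k)
=\operatorname*{Ave}_{\theta}\Big\langle\sum_{k=1}^N\theta_kx_{i_k},\sum_{k=1}^N\theta_kw_k\Big\rangle
\le KN^{1/2}\cdot4N^{1/4}.
$$
This is false for large $N$, which proves Claim 1.

Since $C=F^\perp$, Claim 1 says that $\operatorname{dist}(x_i,C)\to0$. After passing to a subsequence, there are $x_i'\in C$ with $\sum_i\|x_i-x_i'\|<\infty$. Then $(x_i')$ has an upper $\ell^2$-estimate. But $C\approx\ell^{3/2}$, and every operator $\ell^2\to\ell^{3/2}$ is compact by Pitt's theorem [LT, 2.c.3]. Hence $\|x_i'\|\to0$, and so $\|x_i\|\to0$. This is a contradiction.

(ii) For $k\le n$ let $b_{k,n}\in X^{**}$ be the sum along the $k$th branch up to level $n$, that is,
$$
b_{k,n}(g)=e_k^*\big((qg)([k,n])\big),\qquad g\in E .
$$

**Claim 2.** *For each $k$ we have $b_{k,n}\to c_k$ in the $w^*$-topology of $X^{**}$ as $n\to\infty$. Here $c_k\in X$ and $\|c_k\|\ge1$.*

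*Proof of Claim 2.* Let $u=qg$. For $m<k$ we have $u_m\in D_m$, so that $e_k^*(u_m)=0$. Hence
$$
b_{k,n}(g)=e_k^*\big(u([1,n])\big)\to e_k^*(Lu)=c_k(g).
$$
By (3.5), $c_k$ lies in $X$ and takes the value $1$ at the unit vector $\iota_k(\iota_ke_k)\in E$.

**Claim 3.** *If $k_1\le n_1<k_2\le n_2<\dots$, then $(b_{k_i,n_i})_i$ has an upper $\ell^2$-estimate with constant $1$.*

*Proof of Claim 3.* The intervals $[k_i,n_i]$ are successive. The definition of the norm of $U$ gives
$$
\sum_i|b_{k_i,n_i}(g)|^2\le\sum_i\big\|(qg)([k_i,n_i])\big\|^2\le\|qg\|^2\le\|g\|^2 .
$$
The claim follows from the Cauchy–Schwarz inequality.

Let $Z=Y^*$, and let $T:X\to Z$ be a bounded operator with $\|Tx\|\ge2\delta\|x\|$ for all $x$, where $\delta>0$. Then
$$
\widehat T=(T^*|_Y)^*:X^{**}\to Y^*
$$
is a $w^*$-continuous extension of $T$. By Claim 2 and the $w^*$-lower semicontinuity of the norm,
$$
\liminf_{n\to\infty}\|\widehat Tb_{k,n}\|\ge\|Tc_k\|\ge2\delta\qquad\text{for every }k. \tag{4.2}
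$$
Start with $k_1=1$. Given $k_i$, use (4.2) to follow the branch $k_i$ to a level $n_i\ge k_i$ where $\|\widehat Tb_{k_i,n_i}\|>\delta$. Then turn into the new branch $k_{i+1}=n_i+1$. By Claim 3, the sequence $(\widehat Tb_{k_i,n_i})_i\subset Z$ has an upper $\ell^2$-estimate. Its norms exceed $\delta$, so it defines a non-compact operator $\ell^2\to Z$.

(iii) This is immediate from (i) and (ii). $\square$

Theorems 3.2 and 4.2 give a negative answer to Question 4.1. Part (iii) also has a non-linear consequence.

**Corollary 4.3.** *$X$ is not Lipschitz equivalent to any dual space.*

*Proof.* Let $f$ be a bi-Lipschitz map of $X$ onto a dual space $Z$. Both $Z$ and $X^{**}$ are separable duals, so $Z$ and $X$ have the Radon–Nikodým property. A Lipschitz map from a separable Banach space into a space with this property has a point of Gâteaux differentiability [BL, Ch. 6]. At such points, the derivatives of $f$ and $f^{-1}$ are isomorphic embeddings $X\to Z$ and $Z\to X$. This contradicts Theorem 4.2.(iii). $\square$

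*Remarks 4.4.* (i) The exponents $3$ and $4$ may be replaced by any $s$ and $p$ with $2<s<p<\infty$. The inequality $s<p$ is used in Lemma 3.1, and $s,p>2$ is used in Theorem 4.2.(i).

(ii) Both $B\approx V^*$ and $X\oplus B\approx X^{**}$ are isomorphic to separable duals. Hence a dual summand cannot in general be cancelled from a separable dual.

## 5. $X$ is never $1$-complemented in its bidual, and related results.

The second question concerns the norm of the projection in (1.1).

**Question 5.1.** *Suppose that $Z$ is complemented in $Z^{**}$. Is there an equivalent norm on $Z$ for which $Z$ is $1$-complemented in $Z^{**}$?*

We need a special case of the result from [G] and [GK] mentioned in the Introduction. It has a short proof.

**Lemma 5.2.** *Suppose that $Z^*$ is separable and that there is a $1$-Lipschitz retraction $r$ of $Z^{**}$ onto $Z$. Then $Z$ is isometric to a dual space.*

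*Proof.* Since $Z^*$ is separable, the norm of $Z$ is Fréchet differentiable on a dense set $S\subset Z\setminus\{0\}$, see [A]. Let $\phi_x\in Z^*$ be the derivative at $x\in S$, and let $Y$ be the closed linear span of these functionals. We have $\|\phi_x\|=1$ and $\phi_x(x)=\|x\|$. Hence the natural map $Z\to Y^*$ is an isometric embedding.

Let $z\in Z^{**}$, and put $h=z-r(z)$. Fix $x\in S$ and $t\ne0$. The point $y=r(z)-x/t$ lies in $Z$, so $\|r(z)-y\|\le\|z-y\|$. This means that
$$
\|x\|\le\|x+th\| .
$$
On the other hand, the estimate given by Fréchet differentiability at $x$ is uniform over bounded sets of directions in $Z$. By Goldstine's theorem and $w^*$-lower semicontinuity it extends to directions in $Z^{**}$, so that
$$
\|x+th\|\le\|x\|+t\,h(\phi_x)+o(t)\qquad\text{as }t\to0 .
$$
Using both signs of $t$, we get $h(\phi_x)=0$. Thus $Z^{**}=Z+Y^\perp$, and the map $Z\to Y^*$ is onto. $\square$

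**Theorem 5.3.** *Let $X$ be the space defined in (3.2).*

(i) *For no equivalent norm on $X$ is there a norm-one projection, or even a $1$-Lipschitz retraction, of $X^{**}$ onto $X$.*

(ii) *For every $\varepsilon>0$ there is an equivalent norm on $X$ for which $X$ is $(1+\varepsilon)$-complemented in $X^{**}$.*

*Proof.* (i) Since $X^*=E$ is separable, this follows from Lemma 5.2 and Theorem 4.2.(iii).

(ii) Let $W=\ker q$, and let $K$ be the $w^*$-closure in $E$ of the unit ball of $W$. Put $\rho(z)=\sup_{g\in K}|z(g)|$ for $z\in X^{**}$. Let $Q$ be the projection (3.6), and put $P=I-Q$.

**Claim.** *$\|Qz\|\le2\|R\|\rho(z)$ and $\rho(Pz)\le\rho(z)$ for all $z\in X^{**}$.*

*Proof of the Claim.* Let $g\in F$ with $\|g\|\le1$, and let $g^{(n)}$ be its restriction to $[1,n]$. The elements $g^{(n)}-\iota_{n+1}qg^{(n)}$ lie in $W$, have norm at most $2$, and converge to $g$ coordinatewise. Hence $g/2\in K$. It follows that $\|z|_F\|\le2\rho(z)$, and (3.6) gives the first inequality.

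Next, $Pz\in X$ is $w^*$-continuous on $E$, and $Qz$ vanishes on $W$. Therefore
$$
\rho(Pz)=\|(Pz)|_W\|=\|z|_W\|\le\rho(z).
$$
This proves the Claim.

For $\eta>0$ define an equivalent norm on $X$ by $|x|=\rho(x)+\eta\|x\|$. Its dual unit ball is the $w^*$-compact convex set $K+\eta\{g\in E:\|g\|\le1\}$. So its bidual norm is $|z|=\rho(z)+\eta\|z\|$. By the Claim,
$$
|Pz|\le\rho(z)+\eta\|z\|+\eta\|Qz\|\le(1+2\eta\|R\|)\,|z| .
$$
It suffices to take $\eta\le\varepsilon/(2\|R\|)$. $\square$

In our example $X^{**}/X\approx B$, and $B^{**}/B\approx\ell^{3/2}$ by (3.1). Thus taking the quotient in the bidual twice leads to a reflexive space. The following observation shows that this second quotient has to be infinite-dimensional.

**Proposition 5.4.** *Suppose that $Z$ is complemented in $Z^{**}$ and that $Z^{**}/Z$ is reflexive or quasi-reflexive. Then $Z$ is isomorphic to a dual space.*

*Proof.* Write $Z^{**}=Z\oplus N$, and let $\Pi$ be the projection onto $N$ along $Z$. Let $\kappa:N^{**}\to Z^{**}$ be the $w^*$-continuous extension of the inclusion $N\subset Z^{**}$. Then $\Pi\kappa$ is a projection of $N^{**}$ onto $N$. Its kernel $M$ is finite-dimensional, and $\kappa M\subset Z$.

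Since $N^*$ separates the points of $M$, there is a finite rank operator $A:N\to Z$ with $A^{**}=-\kappa$ on $M$. The $w^*$-continuous operator $\kappa+A^{**}$ vanishes on $M$, so its range is
$$
N_A=\{y+Ay:y\in N\}.
$$
This is a closed complement of $Z$ in $Z^{**}$. An adjoint operator with closed range has $w^*$-closed range. Hence $N_A=Y^\perp$ for some closed subspace $Y\subset Z^*$, and $Z\approx Z^{**}/Y^\perp=Y^*$. $\square$

Our example does not decide the following variants of Questions 4.1 and 5.1. By [GK], a counterexample to (i) would have to contain $\ell^1$.

**Problems 5.5.** (i) *Is every $1$-complemented subspace of a separable dual isomorphic to a dual space?*

(ii) *Suppose that $Z$ is complemented in $Z^{**}$ and $\varepsilon>0$. Can $Z$ always be renormed to be $(1+\varepsilon)$-complemented in $Z^{**}$?*
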